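\documentclass{article}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\newcommand{\ord}{\mathrm{ord}}
\newcommand{\codim}{\mathrm{codim}\,}

\begin{document}

\title{On forms of odd degree over pseudo real closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove the real analogue of Ax's conjecture. Over a pseudo real closed field, for example the field of all totally real
algebraic numbers, forms of odd degrees $d_{1},\dots,d_{r}$ in more than $d_{1}+\dots+d_{r}$ variables have a non-trivial common zero.
This is deduced from a theorem valid over any perfect field, and for any prime $\ell$ not dividing the degrees: the zero locus
contains a geometrically integral subvariety in which the closed points of degree prime to $\ell$ are dense.
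Examples show that the bound on the number of variables is optimal.
\end{abstract}

\tableofcontents

\newpage

Let $X \subset \mathbb{P}^{n-1}$ be the zero locus of forms of degrees $d_{1},\dots,d_{r}$ over a field $k$. Two classical
conditions on the degrees are used to produce points on $X$. The first is the inequality
$$d_{1}+\dots+d_{r}<n.$$
J. Ax conjectured that it forces $X$ to have a rational point when $k$ is perfect and pseudo algebraically closed, which means that every
geometrically integral $k$-variety has a rational point (\cite{a}). In geometric terms, $X$ should contain a geometrically integral
subvariety, however reducible it may be.

The other is that the degrees be odd. With $r<n$, this forces $X$ to have a point over every real closed field containing $k$,
and it is the starting point of S. Lang's theory of oddly $C_{i}$ fields (\cite{l2}).

Both conditions are relevant to the pseudo real closed fields of A. Prestel (\cite{pr}), over which a geometrically integral
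variety has a rational point as soon as it has a smooth point in each real closure. The main example is the field $\mathbb{Q}^{tr}$ of
totally real algebraic numbers (\cite{mb,p}). The real analogue of Ax's conjecture asks whether the two conditions together give a
rational point over such a field. For instance, does every rational form of odd degree $d$ in $d+1$ variables have a non-trivial totally real
zero? For a geometrically integral hypersurface the answer is immediately yes. In general, one has to find a single subvariety which is
geometrically integral and also has smooth real points. \\

Ax's conjecture was proved in characteristic zero by J. Koll\'ar (\cite{k}), and A. Hogadi and C. Xu showed that the subvariety can then be
chosen rationally connected (\cite{hx}). In positive characteristic the published results we know of need a hypothesis on $k$, for example that
its Galois group is abelian or that it contains an algebraically closed field (\cite{a}, \cite[Ch. $21$]{fj}, \cite{s}).
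The proofs in \cite{k,hx} rest on the connectedness theorem for log canonical centres. They do not address real points, and
the minimal log canonical centre of a cubic hypersurface may have none. We do not know of any earlier treatment of the real question. \\

We answer it positively. The theorem we prove concerns any perfect field $k$ and any prime $\ell$ which does not divide the $d_{i}$.
It says that if $\sum d_{i}<n$, then $X$ contains a geometrically integral subvariety in which the closed points of degree prime
to $\ell$ are Zariski dense. The case $\ell=2$ gives the result on pseudo real closed fields. If the information on points is
discarded, what remains is Ax's original statement, in every characteristic.

The same conclusion holds for any number of equations, of arbitrary degrees at most $d$, provided that $X$ contains
over $\overline{k}$ a subvariety of degree prime to $\ell$ and of codimension $c$ in $\mathbb{P}^{n-1}$, with $cd<n$. This
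can be viewed as a non-linear counterpart of the descent of linear subspaces of hypersurfaces in \cite{d,kp}. \\

Our construction borrows three ideas. As with minimal log canonical centres, the subvariety is
geometrically integral because it is the smallest member of a family closed under intersection. We measure singularities by codimensions in
jet spaces, as in the description of the log canonical threshold in \cite{m,elm}, extended to positive characteristic in \cite{z}.
Finally, we let several points of the line collide, as in the fusion product of \cite{fl}. This last operation replaces the connectedness
theorem. Being flat it preserves degrees, so the whole argument can be carried out with cones of degree prime to $\ell$. \\

Section 1 is devoted to cones in jet spaces and to their collisions. The subvariety is constructed in section 2, and the consequences for
rational points are drawn in section 3. We end with examples about the hypotheses. \\

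\textit{Notations:} We fix a perfect field $k$, an algebraic closure $\overline{k}$, and a prime $\ell$, which may be equal to the
characteristic. We put $S:=k[x_{1},\dots,x_{n}]$, $\overline{S}:=S\otimes_{k}\overline{k}$, and
$\mathfrak{m}:=(x_{1},\dots,x_{n})\subset S$. The degree of a closed point is the degree of its residue field over the base field.
A zero of a system of forms always means a non-trivial one.

\newpage

\begin{section}{Preliminaries on cones of jets}

By a cone in a finite dimensional vector space we mean a closed subscheme defined by a proper homogeneous ideal. The Hilbert series of a
cone $W$ has the form $Q(T)/(1-T)^{\dim W}$ for a polynomial $Q$, and the degree of $W$ is $\deg W:=Q(1)$. The reduced origin is thus a cone of degree $1$.
The degree is unchanged by extension of the base field, and has the following standard properties.

\begin{itemize}
\item (\textit{Components}) The degree of an equidimensional cone is a linear combination, with positive integer coefficients, of
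the degrees of its reduced irreducible components. If it is prime to $\ell$, then so is the degree of one of these components.

\item (\textit{Products}) We have $\deg (W\times W')=\deg W\cdot \deg W'$. In particular, taking the inverse image by a surjective linear
map preserves degree and codimension.

\item (\textit{Hypersurfaces}) Let $W$ be an integral cone, and $g$ a form of degree $d\geq 1$ which does not vanish identically on $W$. Then
$W\cap \{g=0\}$ is equidimensional, of dimension $\dim W-1$ and of degree $d\cdot \deg W$.
\end{itemize}

\begin{df}
A cone over $k$ is called admissible if it is integral and its degree is prime to $\ell$.
\end{df}

An admissible cone need not be geometrically irreducible. Its geometric components are conjugate, so they all have the same
degree, which is again prime to $\ell$.

\begin{lem}\label{points}
Every non-empty open subset $U$ of an admissible cone $W$ contains a closed point of degree prime to $\ell$.
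\end{lem}

\textit{Proof:} If $k$ is finite, we replace it by an infinite algebraic extension all of whose finite subextensions have degree prime to $\ell$,
and we replace $W$ by an admissible component. So we can assume that $k$ is infinite. There is then a finite linear projection
$W \longrightarrow \mathbb{A}^{\dim W}$, and its degree is $\deg W$. Over a dense open subset of the target it is flat and has its
fibres in $U$. The fibre over a rational point of this subset is the spectrum of a $k$-algebra of dimension $\deg W$, so one of its
points has degree prime to $\ell$. $\Box$ \\

For $m\geq 1$ we consider the space of jets
$$J_{m}:=(k[t]/t^{m})^{n}$$
as a vector space of dimension $mn$. For $u \in J_{m}\otimes \overline{k}$ and $g \in \overline{S}$, we write $\ord\, g(u)$ for the largest
integer $b\leq m$ such that $t^{b}$ divides $g(u) \in \overline{k}[t]/t^{m}$. When $g$ is a form of degree $d$, each coefficient of $g(u)$ is
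a form of degree $d$ in $u$.

\begin{df}
Let $W$ be a cone in $J_{m}$ or in $J_{m}\otimes \overline{k}$, and $\mathfrak{a}$ an ideal of $S$ or of $\overline{S}$. The order of
$\mathfrak{a}$ along $W$ is
$$\ord_{W}(\mathfrak{a}):=\min \{\ord\, g(u) \; | \; g \in \mathfrak{a},\; u \in W(\overline{k})\}.$$
\end{df}

It is enough to let $g$ run through generators of $\mathfrak{a}$. We have
$$\ord_{W}(\mathfrak{a}+\mathfrak{b})=\min (\ord_{W}(\mathfrak{a}),\ord_{W}(\mathfrak{b})), \qquad
\ord_{W}(\mathfrak{a}^{N})\leq N\,\ord_{W}(\mathfrak{a}).$$
If $W$ is irreducible over $\overline{k}$, the minimum in the definition is attained on a dense open subset of $W$, and therefore
$$\ord_{W}(\mathfrak{a}\mathfrak{b})\leq \ord_{W}(\mathfrak{a})+\ord_{W}(\mathfrak{b}).$$
The codimension of $W$ is always taken in the jet space in which it is given. \\

The next proposition is our main tool.

\begin{prop}\label{coll}
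Let $\Omega \subset \overline{k}$ be a non-empty finite set, stable under $Gal(\overline{k}/k)$. For each $\theta \in \Omega$, let
$W_{\theta} \subset J_{m_{\theta}}\otimes \overline{k}$ be a reduced equidimensional cone of degree prime to $\ell$. Assume that
$m_{\sigma\theta}=m_{\theta}$ and $W_{\sigma\theta}=\sigma W_{\theta}$ for all $\sigma \in Gal(\overline{k}/k)$, and put $M:=\sum m_{\theta}$.

Then there is an admissible cone $W \subset J_{M}$ such that
$$\codim W=\sum_{\theta}\codim W_{\theta}, \qquad \ord_{W}(\mathfrak{a})\geq \sum_{\theta}\ord_{W_{\theta}}(\mathfrak{a})$$
for every ideal $\mathfrak{a}$ of $\overline{S}$.
\end{prop}

\textit{Proof:} We identify $J_{M}$ with the space of $n$-tuples of polynomials in $t$ of degree less than $M$. By the Chinese remainder
theorem, the map
$$\begin{array}{ccc}
J_{M}\otimes \overline{k} & \longrightarrow & \prod_{\theta \in \Omega}J_{m_{\theta}}\otimes \overline{k} \\
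u(t) & \mapsto & (u(\theta+t) \bmod t^{m_{\theta}})_{\theta}
\end{array}$$
is a linear isomorphism. The inverse image of $\prod W_{\theta}$ is reduced and stable under the Galois group, so it comes from a cone
$Y \subset J_{M}$ defined over $k$. This cone is equidimensional of codimension $\sum \codim W_{\theta}$, and its degree
$\prod \deg W_{\theta}$ is prime to $\ell$.

Let $\mathcal{Y} \subset J_{M}\times \mathbb{A}^{1}$ be the closure, with its reduced structure, of the image of
$$\begin{array}{ccc}
Y\times \mathbb{G}_{m} & \longrightarrow & J_{M}\times \mathbb{A}^{1} \\
(u(t),\epsilon) & \mapsto & (u(t/\epsilon),\epsilon).
\end{array}$$
As $u(t) \mapsto u(t/\epsilon)$ is linear, $\mathcal{Y}$ is a family of cones. The graded pieces of its coordinate ring are finitely generated
torsion free $k[\epsilon]$-modules, hence free. The fibre $Y_{0}$ over $\epsilon=0$ therefore has the same Hilbert series as $Y$, and so
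the same dimension and degree. It is equidimensional, being a Cartier divisor in the equidimensional scheme $\mathcal{Y}$. We
take for $W$ a reduced irreducible component of $Y_{0}$ of degree prime to $\ell$.

Now let $g \in \mathfrak{a}$ and $b_{\theta}:=\ord_{W_{\theta}}(\mathfrak{a})$. For $u \in Y(\overline{k})$, the polynomial $g(u(t))$ is
divisible by $\prod (t-\theta)^{b_{\theta}}$. So for $(u,\epsilon) \in \mathcal{Y}(\overline{k})$ with $\epsilon\neq 0$, the polynomial
$g(u(t))$ is divisible by
$$\prod_{\theta}(t-\epsilon\theta)^{b_{\theta}}.$$
This product is monic in $t$, so the remainder of the division depends polynomially on $(u,\epsilon)$. The remainder thus vanishes on all of
$\mathcal{Y}(\overline{k})$. At $\epsilon=0$ this says that $t^{\sum b_{\theta}}$ divides $g(u(t))$. $\Box$ \\

We call such a $W$ a collision of the $W_{\theta}$. Two cases will be used.

\begin{itemize}
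\item With $\Omega=\{0,1\}$ we obtain a collision of two admissible cones, and by iteration a collision of any finite number of them.

\item Let $V \subset J_{m}\otimes \overline{k}$ be an integral cone of degree prime to $\ell$, defined over a finite Galois extension
$L=k(\theta)$ of $k$. With $\Omega$ the set of conjugates of $\theta$ and $W_{\sigma\theta}:=\sigma V$, we obtain a collision of the
cones $\sigma V$, for $\sigma \in Gal(L/k)$.
\end{itemize}

\textit{Remark:} In the second case $[L:k]$ is allowed to be divisible by $\ell$. The degrees of the conjugates are multiplied
in a collision, whereas they would be added in a union.

\end{section}

\begin{section}{Construction of the subvariety}

Let $f_{1},\dots,f_{r} \in S$ be non-zero forms of positive degrees $d_{1},\dots,d_{r}$, with $r\geq 1$. We denote by $I$ the ideal they generate and by
$X \subset \mathbb{P}^{n-1}$ their zero locus. We put
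$$\lambda:=\inf_{W} \frac{\codim W}{\ord_{W}(I)},$$
where $W$ runs through the admissible cones of all the spaces $J_{m}$ such that $\ord_{W}(I)>0$. The origin of $J_{1}$ is one of them, so
$0\leq \lambda \leq n$. From now on, admissible cones are understood to lie in jet spaces.

\begin{df}
The excess of an admissible cone $W$ is
$$e(W):=\codim W-\lambda\, \ord_{W}(I).$$
A homogeneous ideal $\mathfrak{a} \subset \mathfrak{m}$ is called essential if for every $\varepsilon>0$ there is an admissible cone $W$ such that
$$e(W)<\varepsilon\, \ord_{W}(\mathfrak{a}).$$
\end{df}

By the definition of $\lambda$ we always have $e(W)\geq 0$, and the ideal $I$ is essential. By \ref{coll}, the excess of a collision of admissible
cones is at most the sum of their excesses.

\begin{prop}\label{prime}
There is a largest essential ideal $\mathfrak{p}$. It contains $I$, and $\mathfrak{p}\overline{S}$ is a prime ideal.
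\end{prop}

\textit{Proof:} Let $\mathfrak{a}$ and $\mathfrak{a}'$ be essential, and $\varepsilon>0$. Choose admissible cones $W$ and $W'$ with
$e(W)<\varepsilon b$ and $e(W')<\varepsilon b'$, where $b:=\ord_{W}(\mathfrak{a})$ and $b':=\ord_{W'}(\mathfrak{a}')$. Both $b$ and $b'$ are
positive. A collision $W''$ of $b'$ copies of $W$ and $b$ copies of $W'$ satisfies
$$e(W'')<2\varepsilon bb', \qquad \ord_{W''}(\mathfrak{a}+\mathfrak{a}')\geq bb'.$$
So $\mathfrak{a}+\mathfrak{a}'$ is essential. As $S$ is noetherian there is a largest essential ideal $\mathfrak{p}$, and it contains $I$.
If $(\sqrt{\mathfrak{p}})^{N} \subset \mathfrak{p}$, then $\ord_{W}(\sqrt{\mathfrak{p}})\geq \ord_{W}(\mathfrak{p})/N$ for every $W$. Hence
$\sqrt{\mathfrak{p}}$ is essential, and $\mathfrak{p}$ is radical. \\

Since $k$ is perfect we can write $\mathfrak{p}\overline{S}=\mathfrak{q}_{1}\cap \dots \cap \mathfrak{q}_{s}$, where the $\mathfrak{q}_{j}$ are
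the minimal primes of $\mathfrak{p}\overline{S}$. They are homogeneous, and are permuted by the Galois group. By Galois descent, the sum of all the
conjugates of $\mathfrak{q}_{j}$ has the form $\mathfrak{b}_{j}\overline{S}$, for a homogeneous ideal $\mathfrak{b}_{j} \subset \mathfrak{m}$.
We claim that one of the $\mathfrak{b}_{j}$ is essential.

Let $\varepsilon>0$, and let $W$ be admissible with $e(W)<\varepsilon b$, where $b:=\ord_{W}(\mathfrak{p})$. Let $V$ be an irreducible
component of $W\otimes \overline{k}$. As $\mathfrak{q}_{1}\cdots \mathfrak{q}_{s} \subset \mathfrak{p}\overline{S}$, there is an index $j$ with
$\ord_{V}(\mathfrak{q}_{j})\geq b/s$. Choose a finite Galois extension $L/k$, of degree $N$, over which $V$ and
$\mathfrak{q}_{1},\dots,\mathfrak{q}_{s}$ are defined, and let $W'$ be a collision of the cones $\sigma V$, for $\sigma \in Gal(L/k)$.

Each $\sigma V$ is a component of $W\otimes \overline{k}$. So $\codim W'=N\,\codim W$ and $\ord_{W'}(I)\geq N\,\ord_{W}(I)$, which gives
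$e(W')<N\varepsilon b$. On the other hand, if $\mathfrak{q}$ is a conjugate of $\mathfrak{q}_{j}$, there are at least $N/s$ elements $\sigma$ with
$\sigma\mathfrak{q}_{j}=\mathfrak{q}$, and for each of them $\ord_{\sigma V}(\mathfrak{q})\geq b/s$. Hence
$\ord_{W'}(\mathfrak{q})\geq Nb/s^{2}$. This holds for all the conjugates $\mathfrak{q}$, so
$$e(W')<s^{2}\varepsilon\, \ord_{W'}(\mathfrak{b}_{j}).$$
The index $j$ depends on $\varepsilon$, but some index occurs for arbitrarily small values of $\varepsilon$. This proves the claim.

For this index we have $\mathfrak{b}_{j} \subset \mathfrak{p}$, and so
$\mathfrak{q}_{j} \subset \mathfrak{b}_{j}\overline{S} \subset \mathfrak{p}\overline{S} \subset \mathfrak{q}_{j}$. $\Box$ \\

We define $Z \subset X$ to be the closed subscheme of $\mathbb{P}^{n-1}$ given by $\mathfrak{p}$. No hypothesis on the degrees has been made so far,
and $Z$ is empty if $\mathfrak{p}=\mathfrak{m}$.

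\begin{thm}\label{main}
Suppose that one of the two following conditions holds.
\begin{itemize}
\item[(A)] The degrees $d_{i}$ are prime to $\ell$, and $D:=d_{1}+\dots+d_{r}<n$.

\item[(B)] The scheme $X\otimes \overline{k}$ contains an integral closed subscheme of degree prime to $\ell$ and of codimension $c$ in
$\mathbb{P}^{n-1}$, and $D:=c\cdot \max d_{i}<n$.
\end{itemize}
Then $Z$ is non-empty and geometrically integral, and its closed points of degree prime to $\ell$ are Zariski dense.
\end{thm}

\textit{Proof:} The conditions (A) and (B) are used only in the following lemma.

\begin{lem}\label{div}
For every admissible cone $W$ we have $e(W)\geq (n-D)\,\ord_{W}(\mathfrak{m})$.
\end{lem}

\textit{Proof:} Let $W \subset J_{m}$, $a:=\ord_{W}(I)$ and $b:=\ord_{W}(\mathfrak{m})$. Then $W$ is contained in the subspace $t^{b}J_{m}$,
which has codimension $nb$. Let $W'$ be the inverse image of $W$ by the surjective linear map $t^{b} : J_{m} \longrightarrow t^{b}J_{m}$.
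It is admissible. Since $f_{i}(t^{b}u)=t^{d_{i}b}f_{i}(u)$, we have
$$\codim W'=\codim W-nb, \qquad \ord_{W'}(f_{i})\geq a-d_{i}b.$$

Suppose that (A) holds. Consider the coefficients of $t^{j}$ in $f_{i}(u)$, for $1\leq i\leq r$ and $\max(0,a-d_{i}b)\leq j<a$. There are at most $Db$ of them, and
they are forms on $J_{m}$ of degrees prime to $\ell$. Starting from $W'$, we treat them one after the other. If the form vanishes on the
current cone we keep this cone. If not, we replace the cone by an admissible component of its intersection with the corresponding hypersurface.
We end with an admissible cone $W''$ such that $\ord_{W''}(I)\geq a$, and therefore
$$\lambda a\leq \codim W''\leq \codim W-nb+Db.$$

Suppose that (B) holds, and put $d:=\max d_{i}$. Let $V \subset J_{1}\otimes \overline{k}$ be the affine cone over the given subscheme, and
$L/k$ a finite Galois extension, of degree $N$, over which it is defined. We have $\ord_{\sigma V}(I)=1$ for every $\sigma$. A collision of the
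$\sigma V$ has codimension $Nc$, and the order of $I$ along it is at least $N$. Hence $\lambda\leq c$. From $e(W')\geq 0$ we get
$$\codim W-nb\geq \lambda (a-db)\geq \lambda a-Db.$$
In both cases this is the required inequality. $\Box$ \\

By \ref{div} the ideal $\mathfrak{m}$ is not essential. So $\mathfrak{p}\neq \mathfrak{m}$, and by \ref{prime} the scheme $Z$ is non-empty and
geometrically integral. \\

Let $U$ be a non-empty open subset of $Z$, and $q\geq 1$ the height of $\mathfrak{p}$. The affine cone over $Z$ is generically smooth. After
renumbering the variables, we can therefore find forms $g_{1},\dots,g_{q} \in \mathfrak{p}$ such that
$$\Delta:=\det \left( \frac{\partial g_{i}}{\partial x_{j}} \right)_{1\leq i,j\leq q} \notin \mathfrak{p}.$$
These forms generate $\mathfrak{p}S_{\mathfrak{p}}$. We can then choose a form $h \notin \mathfrak{p}$ of positive degree, which is a multiple
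of $\Delta$, vanishes on $Z-U$, and satisfies $h\mathfrak{p} \subset (g_{1},\dots,g_{q})$. A solution of $g_{1}=\dots=g_{q}=0$, $h\neq 0$
in an extension field of $k$ thus defines a point of $U$.

\begin{lem}\label{approx}
There exist a finite extension $L/k$ of degree prime to $\ell$, an integer $\beta\geq 0$, and $u \in L[t]^{n}$, such that
$h(u)$ has $t$-adic valuation $\beta$, and all the $g_{i}(u)$ are divisible by $t^{2\beta+1}$.
\end{lem}

\textit{Proof:} As $h \notin \mathfrak{p}$, the ideal $(h)$ is not essential. So there is $\eta>0$ such that
$e(W)\geq \eta\, \ord_{W}(h)$ for every admissible $W$. As $\mathfrak{p}$ is essential, there is an admissible $W \subset J_{m}$ with
$e(W)<\frac{\eta}{2}\,\ord_{W}(\mathfrak{p})$. Putting $\beta:=\ord_{W}(h)$, we obtain
$$2\beta<\ord_{W}(\mathfrak{p})\leq m.$$
The coefficient of $t^{\beta}$ in $h(u)$ is then non-zero on a non-empty open subset of $W$. By \ref{points} this subset contains a closed point
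whose residue field $L$ has degree prime to $\ell$. We take for $u$ a lift of this point to $L[t]^{n}$. $\Box$ \\

We now apply Newton's method over the henselization $R$ of $L[t]$ at $t=0$. Let $g:=(g_{1},\dots,g_{q})$ and $\delta:=\Delta(u)$.
Let $A$ be the matrix $(\partial g_{i}/\partial x_{j})(u)$, for $1\leq i,j\leq q$, and $A^{*}$ its adjugate. The valuation $\alpha$ of $\delta$ is at most $\beta$,
so $g(u)=\delta^{2}w$ with $w \in t^{\nu}R^{q}$, where $\nu:=2\beta+1-2\alpha\geq 1$. For $y \in R^{q} \subset R^{n}$, Taylor's formula gives
$$g(u+\delta y)=\delta^{2}w+\delta Ay+\delta^{2}Q(y)=\delta A\,(y+A^{*}w+A^{*}Q(y)),$$
where $Q$ has only terms of degree at least $2$. By Hensel's lemma the last factor vanishes for some $y \in t^{\nu}R^{q}$. Then
$u':=u+\delta y$ satisfies $g(u')=0$. As $\alpha+\nu>\beta$, we also have $h(u')\neq 0$. So $u'$ defines a point of $U$ with values in the
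fraction field of $R$.

The ring $R$ is the inductive limit of the rings of \'etale neighbourhoods of the origin in $\mathbb{A}^{1}_{L}$. Hence there are a smooth
connected projective curve $C$ over $L$ with a rational point, a dense open subset $C^{\circ} \subset C$, and a $k$-morphism
$C^{\circ} \longrightarrow U$. By weak approximation in the function field of $C$, the rational point is linearly equivalent to a divisor supported on $C^{\circ}$.
This divisor has degree $1$, so $C^{\circ}$ has a closed point of degree prime to $\ell$ over $L$, and therefore over $k$. Its image
is a closed point of $U$ of degree prime to $\ell$. $\Box$ \\

By applying the theorem to a generic linear section, one can also control the dimension.

\begin{prop}\label{dim}
Under (A) or (B), $X$ contains a geometrically integral closed subvariety $Z'$, of codimension at most $D$ in $\mathbb{P}^{n-1}$,
in which the closed points of degree prime to $\ell$ are dense.
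\end{prop}

\textit{Proof:} Let $K_{0}$ be the field of rational functions over $k$ in the entries of a matrix of size $n\times (D+1)$, and $K$ its perfect
closure. The columns of the matrix span a generic linear subspace $H\simeq \mathbb{P}^{D}_{K}$ of $\mathbb{P}^{n-1}_{K}$. The restrictions
of the $f_{i}$ to $H$ are non-zero, and they again satisfy (A) or (B). For (B), we cut the given subscheme successively by the equations of $H$, keeping at
each step a component of degree prime to $\ell$. The result has codimension at most $c\leq D$ in $H$.

Let $Z_{H} \subset H$ be the $K$-variety given by \ref{main}, and $Z'$ the closure of its image in $\mathbb{P}^{n-1}_{k}$, with the reduced structure. As $k$ is
algebraically closed in $K$, and $K$ in $K(Z_{H})$, the variety $Z'$ is geometrically integral. It meets the generic linear subspace of
dimension $D$, so its codimension is at most $D$.

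Let $U \subset Z'$ be a non-empty open subset. Its inverse image in $Z_{H}$ has a closed point of degree prime to $\ell$ over $K$. So $U$ has a
point in a finite extension of $K_{0}$ whose separable degree is prime to $\ell$. Spreading out, we find a dense open subset $T_{0}$ of an affine
space over $k$, a finite \'etale cover $T_{1} \longrightarrow T_{0}$ of degree prime to $\ell$, a finite surjective radicial morphism
$T_{2} \longrightarrow T_{1}$, and a morphism $T_{2} \longrightarrow U$. By \ref{points}, $T_{0}$ has a closed point of degree prime to $\ell$. The
same is then true for $T_{1}$, for $T_{2}$ because $k$ is perfect, and finally for $U$. $\Box$

\end{section}

\begin{section}{Rational points}

We keep the notations of the previous section.

\begin{df}{(\cite{pr})}
A field $k$ of characteristic zero is pseudo real closed if every geometrically integral $k$-variety which has a smooth point in each real
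closure of $k$ has a $k$-rational point.
\end{df}

\begin{thm}\label{prc}
Let $k$ be a pseudo real closed field. Then forms over $k$ of odd degrees $d_{1},\dots,d_{r}$, in $n>d_{1}+\dots+d_{r}$ variables,
have a common zero in $k$. The same is true for forms of arbitrary degrees which satisfy (B) for $\ell=2$.
\end{thm}

\textit{Proof:} By \ref{main} with $\ell=2$, the smooth locus of the geometrically integral variety $Z$ has a closed point of odd degree.
An extension of $k$ of odd degree embeds in every real closure of $k$. So $Z(k)$ is not empty. $\Box$ \\

\textit{Remark:} If $k$ is perfect and pseudo algebraically closed, and the degrees are arbitrary, we can apply \ref{main} with any prime $\ell$ not dividing
$d_{1}\cdots d_{r}$. This gives a common zero as soon as $n>\sum d_{i}$, so that $k$ is a $C_{1}$ field. \\

The theorem applies to $\mathbb{Q}^{tr}$. A more precise statement follows from the theorem of L. Moret-Bailly
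(\cite{mb}), which we use in the following form. Let $U$ be a smooth geometrically integral variety over a number field $k$, and $\Sigma$ a finite set of places such that
$U(k_{v})\neq \emptyset$ for all $v \in \Sigma$. Then $U$ has a point in a finite extension of $k$ in which all the places of $\Sigma$ split completely.

\begin{cor}
Let $k$ be a number field, and $f_{1},\dots,f_{r}$ forms over $k$ of odd degrees $d_{i}$, in $n>\sum d_{i}$ variables. There is a finite set
$\Sigma_{0}$ of non-archimedean places with the following property. For every finite set of places $\Sigma$ disjoint from $\Sigma_{0}$, the
$f_{i}$ have a common zero in a finite extension of $k$ in which all the places of $\Sigma$ split completely.

In particular, if $k$ is totally real, they have a common zero in a totally real number field.
\end{cor}

\textit{Proof:} Let $U$ be the smooth locus of $Z$, for $\ell=2$. It has a closed point of odd degree, and so a point at every archimedean place.
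By the Lang-Weil estimates and Hensel's lemma, it has a point at all but finitely many of the other places. We take for $\Sigma_{0}$ the set of exceptions,
and apply the theorem just recalled. $\Box$ \\

As \ref{prc} holds for systems, the usual argument of \cite{l1,l2} extends it to function fields.

\begin{cor}
Let $K$ be an extension of transcendence degree $m$ of a pseudo real closed field. Then forms over $K$ of odd degrees $d_{1},\dots,d_{r}$,
in $n>\sum d_{i}^{m+1}$ variables, have a common zero in $K$.
\end{cor}

\textit{Proof:} Let $P_{j}$ be the property that forms of odd degrees in $n>\sum d_{i}^{j}$ variables have a common zero. By \ref{prc} a
pseudo real closed field satisfies $P_{1}$. The property $P_{j}$ passes to finite extensions, by expanding the unknowns and the equations in a basis,
and hence to algebraic extensions. It remains to see that if $F$ satisfies $P_{j}$, then $F(t)$ satisfies $P_{j+1}$. We can assume that the
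coefficients are polynomials of degree at most $\kappa$, and we look for a zero consisting of polynomials of degree at most $N$. This gives a
system over $F$ in $n(N+1)$ unknowns, with at most $d_{i}N+\kappa+1$ equations of degree $d_{i}$ for each $i$. If $n>\sum d_{i}^{j+1}$, then
$n(N+1)>\sum (d_{i}N+\kappa+1)d_{i}^{j}$ for $N$ large. $\Box$

\end{section}

\begin{section}{Examples}

The first two examples concern the hypotheses of \ref{main} and \ref{prc}. The other two show how the choice of the subvariety is
constrained by the prime $\ell$.

\begin{enumerate}

\item \textit{Norm forms} \\

Let $d>1$ be odd. For every prime $p$ dividing $d$, a $p$-th root of $2$ has a non-real conjugate, so $2$ is not a $p$-th power in $\mathbb{Q}^{tr}$.
Hence $T^{d}-2$ is irreducible over $\mathbb{Q}^{tr}$. The norm form of the corresponding extension has degree $d$, has $d$ variables, and has no
zero in $\mathbb{Q}^{tr}$. Taking several such forms, and linear forms, in disjoint sets of variables, we see that the inequality $n>\sum d_{i}$ in
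\ref{prc} is optimal for all odd degrees.

If we add variables which do not occur in the equations, the rational zeros form a linear subspace of codimension $\sum d_{i}$. Over a pseudo real closed field the rational points
of the variety $Z'$ of \ref{dim}, for $\ell=2$, are dense. So the bound on its codimension is optimal too.

\item \textit{Sums of squares} \\

For $n\geq 5$ consider the quartic form
$$f=(x_{2}^{2}-x_{1}x_{3})^{2}+(x_{2}x_{3}-2x_{1}^{2})^{2}+(x_{3}^{2}-2x_{1}x_{2})^{2}+x_{4}^{4}+\dots+x_{n}^{4}.$$
Its zeros in an ordered field are the points $(1:\alpha:\alpha^{2}:0:\dots:0)$ with $\alpha^{3}=2$. Over $\mathbb{Q}^{tr}$, the hypersurface $f=0$
therefore has a closed point of degree $3$, and a point in every real closure, but no rational point. So in \ref{prc} the hypothesis that the
degrees are odd cannot be replaced by the existence of a point of odd degree, however large $n$ is.

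\item \textit{A reducible cubic} \\

Let $k=\mathbb{Q}$, $n\geq 4$, and $f=x_{1}(x_{1}^{2}+\dots+x_{n}^{2})$. The hypersurface $X$ is a divisor with normal crossings, and the minimal
log canonical centre of the pair $(\mathbb{P}^{n-1},X)$ is the intersection of its two components. This centre is geometrically integral but has no real point.
Thus for $\ell=2$ the variety $Z$ is not contained in it, and the restriction to admissible cones in the definition of $\lambda$ and
$\mathfrak{p}$ has an effect even in characteristic zero.

\item \textit{Two primes at once} \\

Let $n\geq 6$, $k=\mathbb{C}((s_{1}))\cdots((s_{n}))$, and
$$f=\Big(\sum_{i} s_{i}x_{i}^{2}\Big)\Big(\sum_{i} s_{i}x_{i}^{3}\Big).$$
The field $k$ is henselian for a valuation with value group $\mathbb{Z}^{n}$. Let $p$ be $2$ or $3$, and let $\Gamma$ be the value group of a finite extension of degree prime to $p$.
The index of $\mathbb{Z}^{n}$ in $\Gamma$ is prime to $p$, so the values of the $s_{i}$ are distinct in $\Gamma/p\Gamma$. Hence $\sum s_{i}x_{i}^{p}$ has no
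zero in this extension. In other words, every closed point of the quadric has even degree, and every closed point of the cubic has degree divisible by $3$.

As $f$ has degree $5$, theorem \ref{main} applies both for $\ell=2$ and for $\ell=3$. But an integral subvariety of $X$ lies in one of the two
components, so no subvariety satisfies the conclusion for the two primes simultaneously.

\end{enumerate}

\end{section}

\end{document}
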